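\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\dist}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title[Cutoff for the interchange process]{Cutoff and limit profile for the interchange process on lattices and in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The interchange process on a segment has a cutoff, and the same has long been expected on lattices of any dimension.

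We prove this for tori and boxes in every dimension. We also show that the cutoff window is diffusive and that the limit profile is Gaussian. The result holds on every sequence of weighted graphs that satisfies a one-particle heat kernel bound. In particular it holds in almost every uniformly elliptic, ergodic random environment, where the mixing time is determined to leading order by the homogenized matrix.
\end{abstract}

\maketitle

\section{Introduction}

Place $n$ distinct cards on the $n$ vertices of a connected graph. Each edge $\{x,y\}$ carries a Poisson clock of rate $c(x,y)$, and when it rings the cards at $x$ and $y$ trade places. This is the \emph{interchange process}. A single card performs the random walk with conductances $c$, and the whole deck converges to a uniform permutation.

We ask how long this convergence takes. Let $\lambda$ be the spectral gap of one card. On a lattice, $n$ independent cards would mix abruptly at time $\log n/(2\lambda)$. We show that the interacting cards mix at the same time, in a window of the same order $1/\lambda$, and with the same profile.

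For the complete graph, cutoff goes back to Diaconis and Shahshahani \cite{DS} and the profile was found by Teyssier \cite{Tey}. On lattices, comparison arguments give the order of the mixing time \cite{DSC1}, and Wilson's method \cite{Wil} gives the lower bound that was expected to be sharp. Lacoin \cite{Lac1} proved the matching upper bound on the segment, using a monotonicity that is special to that graph. Tang and Yang \cite{TY} have recently extended his theorem to inhomogeneous conductances on the segment.

More is known for the exclusion process, which is obtained by painting the cards in two colours. Its profile on the cycle was computed in \cite{Lac2}. Hermon, Kozma and Salez \cite{HKS} proved its cutoff on tori of any dimension and on graphs of moderate growth, and Chen \cite{Che} obtained its profile on tori. These results concern a projection of the deck, so they give no upper bound on the mixing time of the permutation. As far as we know, cutoff for the interchange process was open on every lattice of dimension $d\ge2$ and on the cycle, and the profile was open even on the segment.

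Our method has a parallel in the \emph{corrected empirical measure} of Gon\c{c}alves and Jara \cite{GJ}. They pass each test function through the resolvent of the one-particle walk. The drift of the corrected observable is then bounded, and the environment is left in a one-particle problem that can be solved separately from the interaction.

We use the one-particle walk at two levels. First we correct the observables: the density of the process is approximately the exponential of an empirical measure of the cards, tested against eigenfunctions of the one-particle walk. Then we correct the generator itself, replacing the conductances by the one-particle heat kernel at a small macroscopic time. The corrected generator has bounded, spread-out rates and almost the same slow modes, and the interaction between cards becomes a small perturbation. Homogenization is needed only at the end, to compute $\lambda$.

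Other ingredients have their own sources. The corrected generator is dominated by the original one because of the octopus inequality \cite{CLR}, iterated as in Alon and Kozma \cite{AK}. We sort representations by the length of their first row as in \cite{DS}. Comparing a few excitations with free particles is the principle of spin wave theory \cite{CGS}, and a comparison of this kind is used for exclusion in \cite{Che}. Identifying a density from its second moment and a limit law is familiar from \cite{Jan}. What remains is the case in which a positive fraction of the cards is excited. We treat it by removing one vertex at a time with the Golden--Thompson inequality. Our hypothesis is finite-dimensional in nature, and we do not treat expanders or the hypercube.

Section \ref{s:res} contains the definitions and the statements. In Section \ref{s:prof} we derive the profile from an $\mc L^2$ estimate, and in Section \ref{s:env} we treat the random environment. The $\mc L^2$ estimate is proved in Section \ref{s:L2}, which ends with two applications. Standard facts about heat kernels and representations are collected in the Appendix.

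\section{Notations and results}\label{s:res}

\subsection{The interchange process}
Let $V$ be a set with $n$ elements. Let $c:V\times V\to[0,\infty)$ be symmetric, and assume that the pairs with $c(x,y)>0$ form a connected graph. Denote by $\Sym$ the group of permutations of $V$, by $\nu$ the uniform measure on $\Sym$, and by $(yz)$ the transposition of $y$ and $z$. The interchange process $\sigma_t$ is the Markov chain on $\Sym$ with generator
\[
\mc LF(\sigma)=\sum_{\{y,z\}}c(y,z)\big[F((yz)\sigma)-F(\sigma)\big].
\]
Sums over $\{y,z\}$ always run over unordered pairs of distinct points. Thus $\sigma_t(x)$ is the position of card $x$. We write $\bb P_{\id}$ for the law of the process started from the identity and $\bb P_\nu$ for the stationary law.

Let $f_t(\sigma)=n!\,\bb P_{\id}(\sigma_t=\sigma)$ be the density of $\sigma_t$ with respect to $\nu$. Define
\[
\dist(t)=\tfrac12\,\nu\big(|f_t-1|\big),\qquad \tmix(\eps)=\inf\{t:\dist(t)\le\eps\}.
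\]
The total variation distance $\dist(t)$ is the same for every initial permutation.

\subsection{The one-particle walk}
For $G:V\to\bb R$ let
\[
AG(x)=\sum_yc(x,y)\big[G(x)-G(y)\big].
\]
Let $0=\lambda_0<\lambda_1\le\dots\le\lambda_{n-1}$ be the eigenvalues of $A$, and write $\lambda=\lambda_1$. Choose real eigenfunctions $\psi_j$ with $\psi_0=1$ and $n^{-1}\sum_x\psi_j(x)\psi_l(x)=\delta_{jl}$. The heat kernel of one card is
\[
p_t(x,y)=e^{-tA}(x,y)=\frac1n\sum_{j\ge0}e^{-\lambda_jt}\psi_j(x)\psi_j(y).
\]
Its largest entry $\|p_t\|_\infty$ is attained on the diagonal and is non-increasing in $t$. Set
\[
\theta(t)=n\sum_{j\ge1}e^{-2\lambda_jt}.
\]

From now on we consider a sequence of weighted graphs $(V,c)$ with $n\to\infty$, and we omit $n$ from the notation.

\begin{definition}
The sequence is \emph{regular} if there are constants $C_0\ge1$ and $D>0$ such that, for all large $n$,
\begin{equation}\label{reg}
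\|p_t\|_\infty\le\frac{C_0}{n\,(\lambda t)^{D}}\qquad\text{whenever }(\log n)^{-2}\le\lambda t\le1 .
\end{equation}
\end{definition}

Tori and boxes of $\bb Z^d$ with uniformly elliptic conductances are regular; see Lemma \ref{l:nash}. The letter $C$ denotes constants that do not depend on $n$ and may change from line to line.

\subsection{Cutoff and limit profile}
Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{t:main}
For every regular sequence of weighted graphs,
\[
\lim_{n\to\infty}\ \sup_{t\ge0}\ \Big|\dist(t)-\Big\{2\Phi\Big(\tfrac12\sqrt{\theta(t)}\Big)-1\Big\}\Big|=0 .
\]
In particular, for every $\eps\in(0,1)$,
\[
\tmix(\eps)=\frac{\log n+O(1)}{2\lambda}.
\]
\end{theorem}

\begin{corollary}\label{c:lat}
Fix $d\ge1$, let $n=N^d$, and put unit conductances on nearest-neighbour edges. For the torus $(\bb Z/N\bb Z)^d$ let $\lambda=2-2\cos(2\pi/N)$ and $m=2d$. For the box $\{1,\dots,N\}^d$ let $\lambda=2-2\cos(\pi/N)$ and $m=d$. In both cases, for every $s\in\bb R$,
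\[
\lim_{N\to\infty}\dist\Big(\frac{d\log N+s}{2\lambda}\Big)=2\Phi\Big(\frac{\sqrt m}{2}\,e^{-s/2}\Big)-1 .
\]
\end{corollary}

\subsection{The random environment}
We use the environment of \cite{GJ}. Let $\{a_i(x);\,x\in\bb Z^d,\ 1\le i\le d\}$ be a stationary ergodic random field with values in $[\epsilon_0,\epsilon_0^{-1}]$, where $\epsilon_0>0$. Let $V=\{-N+1,\dots,N\}^d$ with periodic boundary conditions, and give the edge $\{x,x+e_i\}$ the conductance $a_i(x)$. Write
\[
\langle F,G\rangle_N=\frac1n\sum_{x\in V}F(x)\overline{G(x)},
\]
and let $\|\cdot\|_N$ be the associated norm. A periodic function $G$ on $[-1,1]^d$ is identified with the function $x\mapsto G(x/N)$ on $V$. The following homogenization result is taken from \cite[Proposition 2.1]{GJ}; see also \cite{PR}.

\begin{proposition}\label{p:hom}
There is a deterministic positive definite matrix $\mc A$ with the following property. For almost every environment and every smooth periodic $G$, the solution $G^N$ of
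\begin{equation}\label{res}
G^N+N^2AG^N=G-\nabla\cdot\mc A\nabla G
\end{equation}
satisfies $\|G^N-G\|_N\to0$.
\end{proposition}

\begin{theorem}\label{t:env}
Let $\gamma=\pi^2\min\{k\cdot\mc Ak;\ k\in\bb Z^d\setminus\{0\}\}$. For almost every environment the conclusions of Theorem \ref{t:main} hold, and for every $\eps\in(0,1)$,
\[
\lim_{N\to\infty}\frac{\tmix(\eps)}{N^2\log N}=\frac d{2\gamma},\qquad \big|\tmix(\eps)-\tmix(1-\eps)\big|=O(N^2).
\]
\end{theorem}

\section{Proof of Theorem \ref{t:main}}\label{s:prof}

The proof has three steps. We bound the second moment of $f_t$. We prove a central limit theorem for a corrected empirical measure $W$, both in equilibrium and starting from the identity. Finally we observe that $W$ accounts for the whole second moment, which determines $f_t$.

The first step is the following result, whose proof is given in Section \ref{s:L2}.

\begin{theorem}[$\mc L^2$ estimate]\label{t:L2}
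Consider a regular sequence, and times $t=t_n$ such that $2\lambda t-\log n$ is bounded. Then
\[
\nu(f_t^2)\le e^{\theta(t)}+o(1).
\]
\end{theorem}

Fix $a\in(0,\infty)$. The function $\theta$ decreases continuously from $n(n-1)$ to $0$, so for large $n$ there is a unique $t=t_n(a)$ with $\theta(t)=a$. By Lemma \ref{l:heat},
\begin{equation}\label{win}
2\lambda t=\log n+O(1).
\end{equation}
Let $J=\{j\ge1;\ \lambda_j\le4\lambda\}$. By the same lemma, $|J|\le C$ and $|\psi_j|\le C$ for $j\in J$. Define
\[
Y_j(\sigma)=\frac1{\sqrt n}\sum_{x\in V}\psi_j(x)\psi_j(\sigma(x)),\qquad w_j=\sqrt n\,e^{-\lambda_jt},\qquad W=\sum_{j\in J}w_jY_j .
\]
The variable $Y_j$ is the empirical measure of the pairs (card, position), tested against a function adapted to the conductances. It therefore satisfies the closed equation
\begin{equation}\label{closed}
\mc LY_j=-\lambda_jY_j .
\end{equation}
Moreover $Y_j(\id)=\sqrt n$, $\nu(Y_j)=0$ and $\nu(Y_j^2)=n/(n-1)$. The indices outside $J$ contribute at most $n^2e^{-8\lambda t}=O(n^{-2})$ to $\theta(t)$, so
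\begin{equation}\label{wsum}
\sum_{j\in J}w_j^2\longrightarrow a .
\end{equation}

\begin{lemma}\label{l:clt}
The law of $W(\sigma_t)$ converges to $\mc N(0,a)$ under $\bb P_\nu$, and to $\mc N(a,a)$ under $\bb P_{\id}$.
\end{lemma}

\begin{proof}
By \eqref{closed},
\[
M_r=\sum_{j\in J}w_je^{-\lambda_j(t-r)}Y_j(\sigma_r),\qquad 0\le r\le t,
\]
is a martingale with $M_t=W(\sigma_t)$. Under $\bb P_{\id}$ we have $M_0=\sum_Jw_j^2\to a$. Under $\bb P_\nu$ we have $M_0\to0$ in $\mc L^2$, because $e^{-\lambda_jt}\to0$.

The transposition $(yz)$ changes $Y_j$ by
\[
n^{-1/2}\big[\psi_j(\sigma^{-1}y)-\psi_j(\sigma^{-1}z)\big]\big[\psi_j(z)-\psi_j(y)\big],
\]
so the jumps of $M$ are bounded by $Cn^{-1/2}$. By the central limit theorem for martingales \cite[Chapter VIII]{JS}, it is enough to prove that the predictable quadratic variation $\langle M\rangle_t$ converges to $a$ in probability under both laws.

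Put
\[
h_{jl}(y,z)=\big[\psi_j(y)-\psi_j(z)\big]\big[\psi_l(y)-\psi_l(z)\big],\qquad b_{jl}(y,z)=\frac1n\,c(y,z)h_{jl}(y,z).
\]
Then
\[
\langle M\rangle_t=\sum_{j,l\in J}w_jw_l\int_0^te^{-(\lambda_j+\lambda_l)(t-r)}\,\Gamma_{jl}(\sigma_r)\,dr,
\]
where
\[
\Gamma_{jl}(\sigma)=\sum_{\{y,z\}}b_{jl}(y,z)\,h_{jl}(\sigma^{-1}y,\sigma^{-1}z).
\]
We have $\sum b_{jl}=\lambda_j\delta_{jl}$ and, by the Cauchy--Schwarz inequality, $\sum|b_{jl}|\le4\lambda$. The function $h_{jl}$ is bounded by $C$, and its average over distinct pairs is $2\delta_{jl}\,n/(n-1)$. Hence
\[
|\Gamma_{jl}|\le C\lambda,\qquad \nu(\Gamma_{jl})=2\lambda_j\delta_{jl}\,\frac n{n-1}.
\]
If each $\Gamma_{jl}$ is replaced by its mean, the expression for $\langle M\rangle_t$ converges to $a$ by \eqref{wsum}.

To justify this replacement, fix $j,l$ and let $\bar\Gamma=\Gamma_{jl}-\nu(\Gamma_{jl})$. For $K>0$, the times $r\le t-K/\lambda$ contribute at most $Ce^{-2K}$. So it remains to show that, for fixed $K$,
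\[
I=\int_{t-K/\lambda}^te^{-(\lambda_j+\lambda_l)(t-r)}\,\bar\Gamma(\sigma_r)\,dr\longrightarrow0
\]
in probability.

Consider $\bb P_\nu$ first, and let $\bar h$ be $h_{jl}$ minus its average over distinct pairs. If $y,z,y',z'$ are distinct, then
\[
\big|\nu\big[\bar h(\sigma^{-1}y,\sigma^{-1}z)\,\bar h(\sigma^{-1}y',\sigma^{-1}z')\big]\big|\le C/n,
\]
since excluding two labels changes the average of $\bar h$ by $O(1/n)$. Now write $\sigma_{r+u}=\tau\sigma_r$, where $\tau$ is independent of $\sigma_r$ and has density $f_u$. For any two pairs $\{y,z\}$ and $\{y',z'\}$, the probability that $\{\tau^{-1}y',\tau^{-1}z'\}$ meets $\{y,z\}$ is at most $4\|p_u\|_\infty$. Conditioning on $\tau$ and using $\|p_u\|_\infty\ge1/n$, we obtain
\[
\big|\bb E_\nu\big[\bar\Gamma(\sigma_r)\bar\Gamma(\sigma_{r+u})\big]\big|\le C\lambda^2\|p_u\|_\infty .
\]
We bound $\|p_u\|_\infty$ by $1$ when $\lambda u\le(\log n)^{-2}$, and by $C_0(\log n)^{2D}/n$ otherwise. This gives
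\[
\bb E_\nu[I^2]\le CK\Big\{\frac1{(\log n)^2}+\frac{K(\log n)^{2D}}n\Big\}\longrightarrow0 .
\]

Under $\bb P_{\id}$, the Markov property at time $t-K/\lambda$ and the Cauchy--Schwarz inequality give
\[
\bb E_{\id}|I|\le\nu\big(f_{t-K/\lambda}^2\big)^{1/2}\,\bb E_\nu[I^2]^{1/2}.
\]
The first factor is bounded, by Theorem \ref{t:L2} and Lemma \ref{l:heat}. This proves the lemma.
\end{proof}

We now identify $f_t$. Let $\xi$ have law $\mc N(0,a)$. The function $g(u)=e^{u-a/2}$ is the density of $\mc N(a,a)$ with respect to $\mc N(0,a)$, and $E[g(\xi)^2]=e^a$. Let $g_K=\min\{g,K\}$, which is bounded and continuous. By Lemma \ref{l:clt},
\[
\nu\big[f_t\,g_K(W)\big]\to E\big[g(\xi)g_K(\xi)\big],\qquad \nu\big[g_K(W)^2\big]\to E\big[g_K(\xi)^2\big].
\]
Expanding the square and applying Theorem \ref{t:L2}, we find
\[
\limsup_{n\to\infty}\nu\big[(f_t-g_K(W))^2\big]\le E\big[(g(\xi)-g_K(\xi))^2\big].
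\]
The right-hand side vanishes as $K\to\infty$. Since $\nu|g_K(W)-1|\to E|g_K(\xi)-1|$, it follows that
\[
\lim_{n\to\infty}\dist\big(t_n(a)\big)=\tfrac12E|g(\xi)-1|=2\Phi\big(\tfrac12\sqrt a\big)-1 .
\]

The functions $a\mapsto\dist(t_n(a))$ are non-decreasing and take values in $[0,1]$. Their limit is continuous and increases from $0$ to $1$. The convergence is therefore uniform, which is the first claim of Theorem \ref{t:main}. The second claim follows from the first and \eqref{win}. \qed

\section{Proof of Theorem \ref{t:env}}\label{s:env}

By Lemma \ref{l:nash} the sequence is regular in every environment, and $N^2\lambda$ is bounded above and below. Since $\log n=d\log N+O(1)$, it is enough to prove that $N^2\lambda\to\gamma$ whenever the conclusion of Proposition \ref{p:hom} holds.

For $k\in\bb Z^d\setminus\{0\}$ let $G_k(u)=e^{i\pi k\cdot u}$ and $\gamma_k=\pi^2k\cdot\mc Ak$. Let $G_k^N$ be the corrected function defined by \eqref{res}. Summing \eqref{res} over $V$ shows that $G_k^N$ has mean zero for large $N$. Also $N^2AG_k^N=(1+\gamma_k)G_k-G_k^N$, so that
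\begin{equation}\label{approx}
\|G_k^N-G_k\|_N\to0,\qquad \|N^2AG_k^N-\gamma_kG_k\|_N\to0 .
\end{equation}
Using $G_k^N$ in the variational formula for $\lambda$ and minimizing over $k$, we get $\limsup N^2\lambda\le\gamma$.

For the lower bound, take a subsequence along which $N^2\lambda$ converges. By ellipticity and Plancherel's identity,
\[
\sum_{k\in V}|k|^2\,|\langle\psi_1,G_k\rangle_N|^2\le CN^2\langle\psi_1,A\psi_1\rangle_N\le C .
\]
The function $\psi_1$ has norm one and mean zero. Hence, along a further subsequence, $|\langle\psi_1,G_k\rangle_N|$ is bounded away from zero for some fixed $k\ne0$. The symmetry of $A$ gives
\[
N^2\lambda\,\langle\psi_1,G_k^N\rangle_N=\langle\psi_1,N^2AG_k^N\rangle_N .
\]
By \eqref{approx} we conclude that $N^2\lambda\to\gamma_k\ge\gamma$ along this subsequence. \qed

\section{The $\mc L^2$ estimate}\label{s:L2}

In this section we prove Theorem \ref{t:L2}. For a symmetric kernel $q\ge0$ on $V$, consider the element
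\[
\Delta_q=\sum_{\{y,z\}}q(y,z)\big[1-(yz)\big]
\]
of the group algebra of $\Sym$, and let $\Delta=\Delta_c$. An inequality between such elements means the corresponding operator inequality in every unitary representation. Each $1-(yz)$ is non-negative in this sense.

The coefficient of $\sigma$ in $e^{-t\Delta}$ is $\bb P_{\id}(\sigma_t=\sigma)$. Let $\Tr$ denote the trace in the regular representation, which is $n!$ times the coefficient of the identity. By the symmetry of the walk, $\nu(f_t^2)=\Tr e^{-2t\Delta}$.

The irreducible representations of $\Sym$ are indexed by the partitions $\rho=(\rho_1,\rho_2,\dots)$ of $n$. We call $n-\rho_1$ the \emph{level} of $\rho$. Then
\begin{equation}\label{levels}
\nu(f_t^2)=\sum_{k=0}^{n-1}S_k,\qquad S_k=\sum_{\rho\text{ of level }k}\dim\rho\;\tr_\rho e^{-2t\Delta},
\end{equation}
and $S_0=1$. We first correct the generator, and then estimate $S_k$ separately for small and large $k$.

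\subsection{The corrected generator}
We need the octopus inequality of Caputo, Liggett and Richthammer \cite[Theorem 2.3]{CLR}.

\begin{proposition}\label{p:oct}
Let $x\in V$ and let $v_y\ge0$ for $y\ne x$. Then
\[
\sum_{\{y,z\}\not\ni x}v_yv_z\big[1-(yz)\big]\le\Big(\sum_{y\ne x}v_y\Big)\sum_{y\ne x}v_y\big[1-(xy)\big].
\]
\end{proposition}

The next lemma is the iteration of \cite{AK}. We include the proof because we need the constant to be exactly one.

\begin{lemma}\label{l:corr}
For every $s>0$ we have $\Delta\ge s^{-1}\Delta_{p_s}$.
\end{lemma}

\begin{proof}
Let $q$ be a symmetric stochastic matrix, and put $B_x=\sum_{y\ne x}q(x,y)[1-(xy)]$. For $y\ne z$,
\[
q^2(y,z)=\sum_{x\ne y,z}q(x,y)q(x,z)+q(y,z)\big[q(y,y)+q(z,z)\big].
\]
Applying Proposition \ref{p:oct} at each $x$ with $v_y=q(x,y)$, we get
\[
\Delta_{q^2}\le\sum_x\big[1-q(x,x)\big]B_x+\sum_xq(x,x)B_x=2\Delta_q .
\]
Therefore $s^{-1}\Delta_{p_s}\le u^{-1}\Delta_{p_u}$ for $u=2^{-m}s$ and every $m\ge1$. As $m\to\infty$ the right-hand side converges to $\Delta$.
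\end{proof}

\subsection{Low levels}
Under the corrected generator, a small number of cards move almost independently.

\begin{lemma}\label{l:low}
Let $(\log n)^{-2}\le\eps\le1/8$, $1\le k<n$ and $t\ge0$. Then
\[
S_k\le\frac1{k!}\Big\{\big(e^{16\eps\lambda t}\,\theta(t)+n^2e^{-6\lambda t}\big)\exp\Big(\frac{2C_0\lambda t}{\eps^{D+1}}\,\frac kn\Big)\Big\}^k .
\]
\end{lemma}

\begin{proof}
Let $\mc M_k$ be the space of functions on $V^k$ that vanish unless the $k$ coordinates are distinct. The group $\Sym$ acts on it by moving all the coordinates. Let $\mc H_k$ be the invariant subspace of those $F\in\mc M_k$ whose sum over any single coordinate is identically zero. By Lemma \ref{l:rep},
\begin{equation}\label{Sk}
S_k\le\binom nk\tr_{\mc H_k}e^{-2t\Delta}.
\end{equation}

Let $s=\eps/\lambda$ and $p=p_s$. For $\mathbf x\in V^k$, let $\mathbf x^{i,y}$ be obtained from $\mathbf x$ by changing $x_i$ into $y$. For $F\in\mc M_k$ put
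\[
\mc D(F)=\frac12\sum_{\mathbf x\text{ distinct}}\ \sum_{i=1}^k\ \sum_{y\notin\{x_1,\dots,x_k\}}p(x_i,y)\big[F(\mathbf x^{i,y})-F(\mathbf x)\big]^2 .
\]
We use the inner product of $\ell^2(V^k)$. Discarding the transpositions that exchange two coordinates of $\mathbf x$, we see that $\langle F,\Delta_pF\rangle\ge\mc D(F)$.

Let $Q=\sum_{i=1}^k(1-p)_i$, where $(1-p)_i$ acts on the $i$-th coordinate of $V^k$. The operator $-Q$ generates $k$ independent walks. Since $F$ vanishes when two coordinates coincide,
\[
\langle F,QF\rangle=\mc D(F)+\sum_{\mathbf x}\sum_{i\ne j}p(x_i,x_j)F(\mathbf x)^2\le\mc D(F)+k^2\|p\|_\infty\langle F,F\rangle .
\]
Together with Lemma \ref{l:corr}, this gives
\begin{equation}\label{free}
\langle F,\Delta F\rangle\ge\frac1s\big\langle F,\big(Q-k^2\|p\|_\infty\big)F\big\rangle .
\end{equation}

The space $\mc H_k$ is contained in the span of the products $\psi_{j_1}\otimes\dots\otimes\psi_{j_k}$ with all $j_i\ge1$. On this span, $Q/s$ has eigenvalues $\tilde\lambda_{j_1}+\dots+\tilde\lambda_{j_k}$, where $\tilde\lambda_j=(1-e^{-s\lambda_j})/s$. By \eqref{free} and the min-max principle,
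\[
\tr_{\mc H_k}e^{-2t\Delta}\le\exp\big(2tk^2\|p\|_\infty/s\big)\Big(\sum_{j\ge1}e^{-2t\tilde\lambda_j}\Big)^k .
\]

If $\lambda_j\le4\lambda$, then $\tilde\lambda_j\ge\lambda_j-s\lambda_j^2/2\ge\lambda_j-8\eps\lambda$. If $\lambda_j>4\lambda$, then $\tilde\lambda_j\ge4\lambda-8\eps\lambda\ge3\lambda$ by monotonicity. Hence
\[
n\sum_{j\ge1}e^{-2t\tilde\lambda_j}\le e^{16\eps\lambda t}\theta(t)+n^2e^{-6\lambda t}.
\]
The lemma follows from \eqref{Sk}, \eqref{reg} and $\binom nk\le n^k/k!$.
\end{proof}

\subsection{High levels}
Lemma \ref{l:low} is of no use when $k$ is a large fraction of $n$. In that range we combine a rough lower bound on the spectrum with a bound on the full trace.

\begin{lemma}\label{l:gap}
There is $c_1>0$ such that $\Delta\ge c_1\lambda k$ in every irreducible representation of level $k$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:heat}, $p_s\ge1/(2n)$ entrywise for $s=C_1/\lambda$. Lemmas \ref{l:corr} and \ref{l:rep} then give
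\[
\Delta\ge\frac{\lambda}{2C_1n}\sum_{\{y,z\}}\big[1-(yz)\big]\ge\frac{\lambda k}{4C_1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:trace}
Fix $\eps\in(0,1/8]$. If $n$ is large enough and $\lambda t\ge\frac13\log n$, then
\[
\Tr e^{-t\Delta}\le n^{5\eps n}.
\]
\end{lemma}

\begin{proof}
Let $s=\eps/\lambda$, $p=p_s$ and $T=t/s$, so that $T\ge(\log n)/(3\eps)$. For $R\subset V$ define
\[
\Delta^R=\sum_{\{y,z\}\subset R}p(y,z)\big[1-(yz)\big],\qquad Z(R)=\frac1{n!}\Tr e^{-T\Delta^R}.
\]
Thus $Z(R)$ is the probability that the interchange process on $R$ with rates $p$ is at the identity at time $T$. By Lemma \ref{l:corr} and the min-max principle, $\Tr e^{-t\Delta}\le n!\,Z(V)$.

Fix $x\in R$ and write $\Delta^R=\Delta^{R\setminus x}+B$, where
\[
B=\sum_{y\in R\setminus x}p(x,y)\big[1-(xy)\big].
\]
Let $\alpha$ and $\beta$ be the probability measures on $\Sym$ given by the coefficients of $e^{-T\Delta^{R\setminus x}}$ and $e^{-TB}$. The measure $\alpha$ is carried by the permutations that fix $x$. Also $\alpha(\sigma)\le\alpha(\id)=Z(R\setminus x)$ for all $\sigma$, because $e^{-T\Delta^{R\setminus x}}$ is a positive definite matrix with constant diagonal in the regular representation. The Golden--Thompson inequality \eqref{GT} therefore gives
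\begin{equation}\label{peel}
Z(R)\le\sum_\sigma\alpha(\sigma^{-1})\beta(\sigma)\le Z(R\setminus x)\,\beta\{\sigma;\ \sigma(x)=x\}.
\end{equation}

The last factor involves only one card. It equals $u(T)$, where $u(r)$ is the probability that the walk on the star with centre $x$ and conductances $p(x,y)$, $y\in R\setminus x$, is at its starting point $x$ at time $r$. This walk leaves $x$ at rate $v=\sum_{y\in R\setminus x}p(x,y)$, and it returns from any leaf at rate at most $\|p\|_\infty$. Hence $u'\le-vu+\|p\|_\infty$, and
\begin{equation}\label{star}
u(T)\le e^{-vT}+\|p\|_\infty/v .
\end{equation}

It remains to choose $x$ well. The spectral decomposition of $p$ gives
\[
\sum_{x,y\in R}p(x,y)\ge|R|^2/n,
\]
so some $x\in R$ has $v\ge|R|/n-\|p\|_\infty$. By \eqref{reg}, $\|p\|_\infty\le C_0\eps^{-D}/n$, which is at most $\eps$ for large $n$. If $|R|\ge4\eps n$ we can thus choose $x$ with $v\ge3\eps$, and then $vT\ge\log n$. By \eqref{peel} and \eqref{star},
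\[
Z(R)\le\frac{C_\eps}n\,Z(R\setminus x),\qquad C_\eps=1+C_0\eps^{-D-1}.
\]

Starting from $R=V$, this step can be performed at least $(1-4\eps)n$ times. Since $Z\le1$, we obtain for large $n$
\[
\Tr e^{-t\Delta}\le n^n\,(C_\eps/n)^{(1-4\eps)n}\le C_\eps^n\,n^{4\eps n}\le n^{5\eps n}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:L2}}
By assumption $e^{2\lambda t}$ is of order $n$. Hence $\theta(t)\le C$ by Lemma \ref{l:heat}, and $n^2e^{-6\lambda t}\le C/n$. Let
\[
\delta=\frac{80^{-D-1}}{10\,C_0}.
\]
We split the sum \eqref{levels} into three parts.

For $k\le\sqrt n$ we use Lemma \ref{l:low} with $\eps=(\log n)^{-2}$. Then $16\eps\lambda t\to0$, and the argument of the other exponential is at most $C(\log n)^{2D+3}/\sqrt n$. Thus $S_k\le(\theta(t)+o(1))^k/k!$ with an error that is uniform in $k$, and
\[
\sum_{0\le k\le\sqrt n}S_k\le e^{\theta(t)}+o(1).
\]

For $\sqrt n<k\le\delta n$ we use Lemma \ref{l:low} with $\eps=1/80$. Each of the two exponentials is at most $e^{\lambda t/5}\le Cn^{1/10}$. Since $k!\ge(\sqrt n/e)^k$,
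\[
\sum_{\sqrt n<k\le\delta n}S_k\le\sum_{k>\sqrt n}\big(Cn^{-3/10}\big)^k\longrightarrow0 .
\]

For $k>\delta n$ we write $e^{-2t\Delta}=e^{-t\Delta}e^{-t\Delta}$ and bound one factor by Lemma \ref{l:gap}. We have $\lambda t\ge\frac13\log n$ for large $n$. Lemma \ref{l:trace} with $\eps=\min\{1/8,\,c_1\delta/30\}$ then gives
\[
\sum_{k>\delta n}S_k\le e^{-c_1\lambda t\delta n}\,\Tr e^{-t\Delta}\le n^{-c_1\delta n/3+5\eps n}\longrightarrow0 .
\]
Adding the three parts proves the theorem. \qed

\subsection{Two applications}\mbox{}

\textbf{Homogeneous lattices.} We prove Corollary \ref{c:lat}. Tori and boxes are regular by Lemma \ref{l:nash}. In both cases $\lambda$ has multiplicity $m$, and every larger eigenvalue is at least $3\lambda/2$ for large $N$. Let $t=(\log n+s)/(2\lambda)$. By \eqref{diag}, the larger eigenvalues contribute at most
\[
C_0\,n\,e^{-\frac32(2\lambda t-1)}=O(n^{-1/2})
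\]
to $\theta(t)$. Therefore $\theta(t)\to me^{-s}$, and Theorem \ref{t:main} applies.

\textbf{Degenerate conductances.} Ellipticity is not always needed. Let $\mc R$ be the largest effective resistance between two vertices. We claim that the sequence is regular if $n\mc R\lambda$ is bounded.

Fix $x$ and let $F=n^{-1}\sum_{j\ge1}\psi_j(x)\psi_j/\lambda_j$. This function has mean zero, and its energy $\sum_yF(y)AF(y)$ equals $F(x)$. Hence
\[
F(x)^2\le\max_y\,[F(x)-F(y)]^2\le\mc R\,F(x),
\]
so $F(x)\le\mc R$. Since $e^{-u}\le1/u$, we get $p_t(x,x)\le1/n+\mc R/t$. This is \eqref{reg} with $D=1$.

For example, consider the segment $\{1,\dots,n\}$ with stationary ergodic resistances $r_x=1/c(x,x+1)$ of finite mean. Almost surely $\mc R=O(n)$, and the test function $x\mapsto r_1+\dots+r_{x-1}$ shows that $\lambda=O(n^{-2})$. Theorem \ref{t:main} therefore gives the window and the profile of the cutoff established in \cite{TY} for this environment.

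\appendix

\section{Heat kernel estimates}

\begin{lemma}\label{l:heat}
For a regular sequence and large $n$, the following hold.
\begin{itemize}
\item[i)] At most $e^4C_0$ eigenvalues satisfy $\lambda_j\le4\lambda$, and $\psi_j^2\le e^4C_0$ for each of them.
\item[ii)] $\theta(t)\ge ne^{-2\lambda t}$ for all $t$, and $\theta(t)\le eC_0\,ne^{-2\lambda t}$ if $2\lambda t\ge1$.
\item[iii)] If $C_1=1+\log(2C_0)$, then $p_{C_1/\lambda}(x,y)\ge1/(2n)$ for all $x,y$.
\end{itemize}
\end{lemma}

\begin{proof}
Taking $t=1/\lambda$ in \eqref{reg} and then averaging over $x$, we get
\begin{equation}\label{diag}
\sum_je^{-\lambda_j/\lambda}\psi_j(x)^2\le C_0,\qquad \sum_je^{-\lambda_j/\lambda}\le C_0 .
\end{equation}
This gives i). For $j\ge1$ and $\lambda s\ge1$ we have $e^{-\lambda_js}\le e^{1-\lambda s}e^{-\lambda_j/\lambda}$. With $s=2t$ this gives the upper bound in ii), and the lower bound is the term $j=1$. With the Cauchy--Schwarz inequality it also gives $|np_s(x,y)-1|\le C_0e^{1-\lambda s}$, which implies iii).
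\end{proof}

\begin{lemma}\label{l:nash}
Fix $d\ge1$ and $\epsilon_0>0$. Boxes and tori of side $N$ in dimension $d$, with nearest-neighbour conductances in $[\epsilon_0,\epsilon_0^{-1}]$, form a regular sequence with $D=d/2$. Moreover $C^{-1}\le N^2\lambda\le C$.
\end{lemma}

\begin{proof}
The bounds on $\lambda$ follow by comparing the Dirichlet form with the one for unit conductances. With respect to the counting measure, the box with unit conductances satisfies the Nash inequality
\[
\|F\|_2^{2+4/d}\le C\big\{\langle F,AF\rangle+N^{-2}\|F\|_2^2\big\}\|F\|_1^{4/d},
\]
and any symmetric walk that satisfies this inequality has $\|p_t\|_\infty\le Ct^{-d/2}$ for $t\le N^2$; see \cite{DSC2}. The inequality survives adding edges and multiplying the conductances by factors bounded below. By monotonicity the heat kernel bound extends to $t\le1/\lambda$, with a larger constant. Finally $t^{-d/2}\le CN^{-d}(\lambda t)^{-d/2}$.
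\end{proof}

\section{Representations and traces}

We use two classical facts about the symmetric group. The first is the branching rule: the restriction of $\rho$ to the permutations of $n-1$ points is the sum of the diagrams obtained by deleting one box \cite{Sag}. In particular $\dim\rho$ is the number of standard tableaux of shape $\rho$. The second is that the sum of all transpositions acts on $\rho$ as the scalar $\sum_{(i,j)\in\rho}(j-i)$ \cite{DS}.

\begin{lemma}\label{l:rep}
Let $\rho$ have level $k\ge1$, and let $\bar\rho=(\rho_2,\rho_3,\dots)$.
\begin{itemize}
\item[i)] The representation $\rho$ occurs in $\mc H_k$ with multiplicity $\dim\bar\rho$.
\item[ii)] $\dim\rho\le\binom nk\dim\bar\rho$.
\item[iii)] $\sum_{\{y,z\}}[1-(yz)]\ge nk/2$ in the representation $\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
The representation $\mc M_j$ is induced from the trivial representation of the permutations of $n-j$ points. By Frobenius reciprocity and the branching rule, the multiplicity of $\rho$ in $\mc M_j$ is the number of ways to build $\rho$ from the single row $(n-j)$ by adding one box at a time. This number is $\dim\bar\rho$ for $j=k$ and zero for $j=k-1$. Summation over one coordinate is an equivariant map from $\mc M_k$ to $\mc M_{k-1}$, so it annihilates every copy of $\rho$. This proves i).

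A standard tableau of shape $\rho$ is determined by the set of the $k$ entries below its first row and by their relative order, which is a standard tableau of shape $\bar\rho$. This proves ii).

Finally,
\[
\sum_{(i,j)\in\rho}(j-i)\le\sum_i\frac{\rho_i(\rho_i-1)}2\le\frac{n(n-k-1)}2 .
\]
Subtracting this from $\binom n2$ gives iii).
\end{proof}

We also use the Golden--Thompson inequality \cite[Chapter IX]{Bha}: for Hermitian matrices $X$ and $Y$,
\begin{equation}\label{GT}
\tr e^{X+Y}\le\tr\big(e^Xe^Y\big).
\end{equation}

\end{document}
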